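\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\T{\mathbf{T}}
\def\cS{\mathcal{S}}
\def\cG{\mathcal{G}}
\def\eps{\varepsilon}
\newcommand\meas{\operatorname{meas}}
\numberwithin{equation}{section}

\begin{document}

\title[A local-global principle for restricted digits]{A local-global principle for Waring's problem with restricted digits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k \geq 2$, and let $D$ be a set of at least two digits in base $b$. We prove the Hardy-Littlewood asymptotic formula for sums of $s$ $k$th powers of $n$-digit integers with digits in $D$, whenever $s > 24k^2 \log b/\log |D|$. For each $k$, this has the best possible order of magnitude.

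When $D$ consists of two coprime digits, Green showed that the corresponding $k$th powers form an asymptotic basis of order at most $b^{160k^2}$. We show that the order is $\rho^k + O(bk)$, uniformly in all parameters, with an explicit $\rho < b$. For $k \geq 3$, with finitely many exceptions in total, it is exactly the number forced by size and congruence conditions. For the digits $0$ and $1$ it equals $(b-1)^k + 1$ for all but finitely many pairs $b \geq 3$, $k \geq 2$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The circle method treats Waring's problem in two stages. One first shows that, with enough variables, the number of representations is governed by local densities. One then asks when those densities are positive. For ordinary $k$th powers the first stage is the expensive one. We will see that for integers with only two digits it is the other way round.

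Fix $k \geq 2$, a base $b \geq 2$ and a set $D \subseteq \{0,\dots,b-1\}$ with $|D| \geq 2$. Put
\[ \cS_n := \Big\{ \sum_{0 \leq i < n} x_i b^i : x_i \in D \Big\}, \qquad K := \Big\{ \sum_{i \geq 1} x_i b^{-i} : x_i \in D\Big\}, \]
and $\cS := \bigcup_{n \geq 0} \cS_n$, so that $0 \in \cS$. The set $K$ has dimension $\alpha := \log |D|/\log b$. Choosing digits independently and uniformly gives a probability measure $\mu$ on it.

Let $G$ be the least $s$ such that all large integers are sums of $s$ $k$th powers of elements of $\cS$. Green \cite{green} proved that $G \leq b^{160k^2}$ when $b \geq 3$ and $D$ consists of two coprime digits, and he raised the prospect of an asymptotic formula for general $D$. Our first theorem gives such a formula. The number of variables it needs is at most of the order of the logarithm of Green's bound.

\begin{theorem}\label{hl}
Suppose that $s > 24k^2/\alpha$. Then the distribution of $\zeta_1^k + \dots + \zeta_s^k$, where the $\zeta_i$ are independent with law $\mu$, has a continuous density $\mathfrak{J}$. The singular series
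\[ \mathfrak{S}_n(m) := \lim_{i \to \infty} \lim_{j \to \infty} i!\, \P_{x_1,\dots,x_s \in \cS_{n + j!}} \big(x_1^k + \dots + x_s^k \equiv m \bmod i!\big) \]
exists and is bounded. With $N := b^n$, the number of solutions to $x_1^k + \dots + x_s^k = m$ with $x_i \in \cS_n$ is
\[ N^{\alpha s - k} \big( \mathfrak{S}_n(m) \mathfrak{J}(m/N^k) + o(1) \big) \]
as $n \to \infty$, uniformly in $m$. Moreover, the sums of $s$ $k$th powers of elements of $\cS$ have positive lower density.
\end{theorem}

Now suppose that $b \geq 3$ and $D = \{d_1,d_2\}$, with $d_1 < d_2$ coprime. Set
\[ \rho := \max \Big( \frac{b d_1}{d_2}, \frac{(b-1)d_2 + d_1}{(b-1)d_1 + d_2} \Big). \]
This is the upper limit of the ratios of consecutive elements of $\cS$, and it satisfies $\sqrt{b/2} \leq \rho < b$. Let $G^*$ be the least $s$ such that, for every $q \geq 1$ and all sufficiently large $m$, there are $x_1,\dots,x_s \in \cS$ with
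\begin{equation}\label{local} \max_i x_i^k \leq m \leq \sum_i x_i^k \qquad \mbox{and} \qquad \sum_i x_i^k \equiv m \pmod q. \end{equation}
Clearly $G \geq G^*$. Our second theorem says that, as a rule, there is no other obstruction.

\begin{theorem}\label{order}
There is an absolute constant $C$ such that the following hold for all $k \geq 2$, $b \geq 3$ and coprime digits $d_1 < d_2$.
\begin{enumerate}
\item We have $\rho^k < G \leq \rho^k + Cbk$.
\item If $\rho^k \geq Cb$, then $G = G^*$.
\item If $D = \{0,1\}$ and $(b-1)^k \geq Cb$, then $G = (b-1)^k + 1$.
\end{enumerate}
\end{theorem}

\emph{Remarks.} If $s < k/\alpha$, a counting argument shows that the sums in Theorem \ref{hl} have density zero, so the dependence on $\alpha$ is sharp. The theorem includes the classical case $\alpha = 1$, where the known proofs of the asymptotic formula also need of order $k^2$ variables \cite{bdg,wooley}. I do not know whether $O(k/\alpha)$ variables always suffice for positive density. For $\alpha = 1$ they do, by recent work of Chow and Dietmann \cite{chow-dietmann}. If $0 \in D$ then $\mathfrak{S}_n$ does not depend on $n$. The proof uses compactness and gives no rate for the $o(1)$.

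Theorem \ref{order} implies that $G \asymp \rho^k$ with absolute constants. The error term in (1) cannot be improved in general: if $D = \{1,b-1\}$ and $k = 2b^j$ then $G \geq \lfloor \rho^k \rfloor + bk/2$, as we show in Section \ref{order-sec}. The hypothesis of (2) fails for only finitely many $(b,k,D)$ with $k \geq 3$, and that of (3) for only finitely many $(b,k)$. When $k = 2$ and $\rho^2 < Cb$, I obtain only $G \asymp b$.

The closest precursor of Theorem \ref{hl} is due to Biggs and Brandes \cite{biggs-brandes}, building on mean value estimates of Biggs \cite{biggs-1,biggs-2}. They prove an asymptotic formula with about $k(k+1)/\alpha$ restricted variables and one unrestricted variable. Their base is a prime greater than $k$, and $D$ is a $B_m$ Sidon set with $m$ very close to $1/\alpha$. The size obstruction in Theorem \ref{order} is familiar over the reals: Cui and Ma \cite{cui-ma} showed that $2^k$ is the right number of $k$th powers for the middle-third Cantor set when $k \geq 4$.\vspace*{8pt}

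\emph{Notation.} We put $e(x) = e^{2\pi i x}$, and $\Vert x \Vert$ is the distance from a real number $x$ to $\Z$. For vectors, $|\cdot|$ is the supremum norm. The symbols $\E$ and $\P$ refer to the uniform distribution unless another is specified. For a set $A$, we write $A^k := \{a^k : a \in A\}$, and $tA$ is the $t$-fold sumset. We put $R_n := (b^n - 1)/(b-1)$. From now on, implied constants may depend on $b,k,D,s$ and $\eps$.

\section{An outline of the argument}

With $N = b^n$, consider the Weyl sum and its maximal version
\[ f_n(\theta) := \E_{x \in \cS_n} e(\theta x^k), \qquad F_n(\theta) := \max_{\deg P < k} \big| \E_{x \in \cS_n} e(\theta x^k + P(x)) \big|, \]
where $P$ ranges over real polynomials. Freezing all digits outside a window of length $l$ shows that
\begin{equation}\label{window} F_n(\theta) \leq F_l(b^{kj}\theta) \qquad (j, l \geq 0,\ j + l \leq n). \end{equation}
Let $\mathfrak{M}(Q)$ be the set of $\theta \in \R/\Z$ lying within $QN^{-k}$ of a fraction with denominator at most $Q$. Theorem \ref{hl} rests on two estimates. The first says where the large values of $F_n$ are.

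\begin{proposition}\label{weyl}
There is $C_1 = C_1(b,k,D)$ such that, if $0 < \delta \leq 1$ and $F_n(\theta) \geq \delta$, then $\theta \in \mathfrak{M}((2/\delta)^{C_1})$.
\end{proposition}

For $f_n$ and two digits this is \cite[Proposition 2.1]{green}. The size of $C_1$ will be irrelevant, which permits a short proof in Section \ref{weyl-sec}. The number of variables is decided by the second estimate, which says how many large values there are.

\begin{proposition}\label{count}
Set $p := 3k^2/\alpha$, and let $\eps, \delta > 0$. Any $N^{-k}$-separated subset of $\{\theta \in \R/\Z : F_n(\theta) \geq \delta\}$ has size $\ll N^{\eps} \delta^{-4p}$.
\end{proposition}

Section \ref{reduction-sec} deduces Theorem \ref{hl} from these two results. The proof of Proposition \ref{count} occupies Sections \ref{proj-sec} to \ref{iter-sec}, and has three ingredients.\vspace*{8pt}

\emph{Removing the linear term.} One would like a form of Vinogradov's mean value theorem for $\cS_n$. The linear equation is an obstacle: if $|D| = 2$ then $|t\cS_n| \leq (t+1)^n$, which is much smaller than $N$ until $t = b-1$. Following \cite{green}, where the idea is credited to \cite{ctv}, we separate the digits in even and odd positions and pass to a box norm. This does not see the linear coefficient of the phase. We prove an essentially sharp mean value estimate for the box norm, in the remaining $k-1$ coefficients.\vspace*{8pt}

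\emph{Projections.} On a short interval, the phase in the box norm is nearly linear in the odd digits, with a coefficient determined by the even digits. Thus $t\cS_n$ is replaced by a sum of dilates with varying coefficients. By a theorem of Shmerkin \cite{shmerkin}, about $2/\alpha$ typical dilates already have full dimension. This is the source of the logarithmic dependence on $b$. A broad-narrow decomposition in the manner of Bourgain and Guth \cite{bourgain-guth} lets us assume that the coefficients are typical, and leads to a local mean value estimate.\vspace*{8pt}

\emph{Iteration.} We apply the local estimate at a sequence of scales, each the $k$th power of the last, and combine the results by H\"older's inequality so that the losses telescope. This is modelled on efficient congruencing \cite{wooley} and decoupling \cite{bdg}.\vspace*{8pt}

Theorem \ref{order} is deduced in Sections \ref{cong-sec} and \ref{order-sec}. The size condition forces us to use at least $\rho^k$ summands, and only a few of them are needed for Theorem \ref{hl}. The others steer the target to a place where both local densities are positive.

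\section{Reduction to two estimates for Weyl sums}\label{reduction-sec}

In this section we prove Theorem \ref{hl}, assuming Propositions \ref{weyl} and \ref{count}. We need two lemmas. The first removes the factor $N^{\eps}$.

\begin{lemma}\label{tail}
If $s > 8p$, there is $c > 0$ such that for all $Q \geq 1$
\[ \int_{\theta \notin \mathfrak{M}(Q)} F_n(\theta)^s \, d\theta \ll Q^{-c} N^{-k}. \]
\end{lemma}
\begin{proof}
Outside $\mathfrak{M}(Q)$ we have $F_n \leq 2Q^{-1/C_1}$. By dyadic summation it is therefore enough to show that $E := \{F_n \geq \delta\}$ has measure $\ll \delta^{-8p-\eps}N^{-k}$. For this it suffices to bound the size of any $N^{-k}$-separated subset of $E$ by $O(\delta^{-8p-\eps})$.

Put $Q_0 := (2/\delta)^{C_1}$, and let $l$ be least with $b^l \geq 4Q_0^2$. If $l > n$, then Proposition \ref{count} gives the bound at once. Suppose that $l \leq n$. Points in different arcs of $\mathfrak{M}(Q_0)$ are then $b^{-kl}$-separated. Since $F_l \geq F_n$, the number of arcs meeting $E$ is $\ll b^{\eps l}\delta^{-4p}$.

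Multiplication by $b^{k(n-l)}$ takes each arc to an interval of length at most $\frac12$. By \eqref{window}, it takes $N^{-k}$-separated points of $E$ in that arc to $b^{-kl}$-separated points at which $F_l \geq \delta$. So each arc holds $\ll b^{\eps l}\delta^{-4p}$ of our points. Since $b^l \ll \delta^{-2C_1}$ and $\eps$ is arbitrary, the bound follows.
\end{proof}

Let $d_1 := \min D$ and $h := \gcd(D - D)$. Given $q$, write $q = q_1q_2$, where $q_1$ divides a power of $b$ and $(q_2,b) = 1$. The residue of $x$ modulo $q_1$ is determined by a bounded number of its last digits.

\begin{lemma}\label{equi}
Fix $q$ and $j$. Choose $x \in \cS_n$ at random, subject to its first $j$ and last $j$ digits being prescribed. As $n \to \infty$, the distribution of $x$ modulo $q_2$ is within $o(1)$ of the uniform distribution on $d_1R_n + h\Z$ modulo $q_2$.
\end{lemma}
\begin{proof}
Write $x = d_1R_n + h\sum_i y_ib^i$, with $y_i \in D' := (D - d_1)/h$. The set $D'$ contains $0$ and has greatest common divisor $1$. So if $q_2 \nmid a$, then $|\E_{y \in D'} e(ab^iy/q_2)|$ is bounded away from $1$, uniformly in $i$. Hence the nontrivial Fourier coefficients of $\sum_i y_ib^i$ modulo $q_2$ tend to zero.
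\end{proof}

In particular, for large $n$, prescribing $j$ leading digits does not change the set of residues modulo $q$ attained by $\cS_n$.

\begin{proof}[Proof of Theorem \ref{hl}]
Note that $s > 8p$. For large $j$ we have $R_{n+j!} \equiv R_n \pmod{q_2}$. By Lemma \ref{equi}, the limit $S_n(a/q) := \lim_{j} f_{n+j!}(a/q)$ therefore exists. The same lemma gives
\begin{equation}\label{major} f_n(a/q + tN^{-k}) = S_n(a/q) I(t) + o(1), \quad I(t) := \int e(t\zeta^k)\, d\mu(\zeta), \end{equation}
uniformly for bounded $q$ and $t$. Apply this and Lemma \ref{tail} with $n + j!$ in place of $n$, and let $j \to \infty$. By Fatou's lemma,
\begin{equation}\label{fatou} \sum_{q} \sum_{a \in (\Z/q\Z)^{\times}} \int_{\max(q,|t|) > Q} |S_n(a/q)I(t)|^s \, dt \ll Q^{-c}, \end{equation}
uniformly in $n$. (Convergence of the local factors is also deduced from a mean value estimate in \cite{biggs-brandes}.)

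The term $q = 1$ shows that $I^s$ is integrable, so the continuous density $\mathfrak{J}$ exists. Since $I(0) = 1$ and $I$ is continuous, \eqref{fatou} also shows that
\[ \sum_q \sum_{a \in (\Z/q\Z)^{\times}} S_n(a/q)^s e(-am/q) \]
converges absolutely, uniformly in $n$ and $m$. By orthogonality, its partial sum over $q \mid i!$ is the inner limit in the definition of $\mathfrak{S}_n(m)$. So $\mathfrak{S}_n(m)$ exists and equals this series.

The number of solutions is $N^{\alpha s}\int_0^1 f_n(\theta)^s e(-m\theta)\, d\theta$. For fixed $Q$, Lemma \ref{tail}, \eqref{major} and \eqref{fatou} show that the integral is
\[ N^{-k}\big(\mathfrak{S}_n(m)\mathfrak{J}(m/N^k) + O(Q^{-c}) + o(1)\big). \]
Letting $Q \to \infty$ gives the asymptotic formula.

Finally, fix $M = i!$ so large that the partial sum over $q \mid M$ is always within $\frac12$ of $\mathfrak{S}_n(m)$. Some class modulo $M$ has limiting probability at least $1/M$. Using Lemma \ref{equi} again, we find that for all large $n$
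\begin{equation}\label{good-class} \mathfrak{S}_n \geq \tfrac12 \mbox{ on some class modulo $M$ which meets } s\cS_n^k. \end{equation}
As $\mathfrak{J}$ is bounded away from zero on some interval, $|s\cS_n^k| \gg N^k$. This gives positive lower density.
\end{proof}

\section{Locating the large values}\label{weyl-sec}

In this section we prove Proposition \ref{weyl}, starting with a weak form. The first step is that of \cite[Section 5]{green}.

\begin{lemma}\label{weak}
There is $c > 0$ such that, if $n$ is large and $F_n(\theta) \geq N^{-c}$, then $|\theta - a/q| \leq N^{1/10-k}$ for some $a$ and some $1 \leq q \leq N^{1/10}$.
\end{lemma}
\begin{proof}
Put $n' := \lfloor n/k\rfloor$ and $X := b^{kn'} \asymp N$. A random element of $\cS_{kn'}$ is $x = \sum_{j<k} b^jy_j$, where the $y_j$ are independent copies of $\sum_{i<n'} x_ib^{ki}$, $x_i \in D$. Put $q_0 := k!\,b^{k(k-1)/2}$. Apart from $q_0\theta y_0\cdots y_{k-1}$, every monomial in the expansion of $\theta x^k + P(x)$ omits one of the $y_j$. So \eqref{window} and Lemma \ref{box} give
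\[ F_n(\theta)^{2^k} \leq \E e(q_0\theta z_1\cdots z_k), \]
where the $z_j$ are independent copies of $z := y_0 - y_1$. If $h'$ is a positive difference of two digits, then for some $c' > 0$
\[ 0 \leq \E e(tz) \leq \exp\Big(-c'\sum_{i<n'}\Vert h'b^{ki}t\Vert^2\Big). \]

We now replace $z$ by a better distributed variable. Let $\eta > 0$ be small. Set $w := \sum_{i<n'} \omega_ib^{ki}$, where the $\omega_i$ are independent, and each is a sum of $A$ independent variables taking the values $-1,0,1$ with probabilities $\frac16,\frac23,\frac16$. If $A = A(b,k,\eta)$ is large, each $\omega_i$ is nearly uniform modulo $b^k$, and so $w$ takes no value with probability greater than $X^{\eta-1}$. Also $|w| \leq AX$.

Since $\frac13(2 + \cos 2\pi t) \geq \exp(-O(\Vert t\Vert^2))$, we have $\E e(th'w) \geq (\E e(tz))^{C'}$ for all $t$, for some constant $C' \geq 1$. Using this and Jensen's inequality in each variable in turn, we obtain a constant $C''$ with
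\[ F_n(\theta)^{C''} \leq \E e(\theta' w_1\cdots w_k), \qquad \theta' := q_0h'^k\theta, \]
where the $w_j$ are independent copies of $w$. Regard the right side as a weighted average over $[-AX,AX]^k$, and remove the weights by Lemma \ref{box}. This gives
\[ \big(X^{-k\eta}F_n(\theta)^{C''}\big)^{2^k} \ll X^{-k}\sum_{|h_1|,\dots,|h_{k-1}| \leq 2AX} \min\big(X,\Vert\theta'h_1\cdots h_{k-1}\Vert^{-1}\big). \]
By Dirichlet's theorem there are coprime $a,q$ with $q \leq X^{k-1/20}$ and $|q\theta' - a| \leq X^{1/20-k}$. As in the proof of Weyl's inequality \cite[Lemmas 2.2 and 2.4]{vaughan}, the right side is $\ll X^{\eta}(q^{-1} + X^{-1} + qX^{-k})$. If $\eta$ and then $c$ are small enough, the hypothesis forces $q \leq X^{1/20}$. The fraction $a/(qq_0h'^k)$ is then as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weyl}]
Let $l_0$ be the least integer which exceeds a suitable large constant and satisfies $b^{-cl_0} \leq \delta$. It suffices to show that $\theta \in \mathfrak{M}(b^{kl_0})$. This is trivial if $l_0 > n$, so suppose otherwise.

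By \eqref{window} and Lemma \ref{weak}, for each $l \in [l_0,n]$ there is a fraction with denominator at most $b^{l/10}$ within $b^{l/10-kl}$ of $\theta$. Distinct fractions with denominators at most $b^{(l+1)/10}$ are $b^{-(l+1)/5}$-separated, so the fractions for $l$ and $l+1$ coincide. Hence $\theta = a/q + \beta$, with $q \leq b^{l_0/10}$ and $|\beta| \leq b^{n/10}N^{-k}$.

We show by downward induction that $|\beta| \leq b^{l/10}N^{-k}$ for all $l \in [l_0,n]$. Suppose that this holds for $l+1$. Then $b^{k(n-l)}\theta$ is within $b^{(l+1)/10-kl}$ of $b^{k(n-l)}a/q$. By \eqref{window} and Lemma \ref{weak}, it is also within $b^{l/10-kl}$ of a fraction with denominator at most $b^{l/10}$. The two fractions again coincide, which gives the claim for $l$. Taking $l = l_0$ finishes the proof.
\end{proof}

\section{Sums of dilates of Cantor sets}\label{proj-sec}

We now begin the proof of Proposition \ref{count}. In this section and the next two we work in base $B := b^2$, and we put
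\[ U_n := \Big\{\sum_{0 \leq i<n} x_iB^i : x_i \in D\Big\}, \qquad Y_n := B^{-n}U_n \subset [0,1). \]
Thus $|U_n| = B^{\alpha n/2}$. Set $r := \lceil 2/\alpha\rceil$, so that $|D|^r \geq B$ and $r < 3/\alpha$.

Our one deep input is the following theorem of Shmerkin, which builds on work of Hochman \cite{hochman}. It is \cite[Theorem 1.11]{shmerkin} for a one-point dynamical system, combined with \cite[Lemma 1.7]{shmerkin}.

\begin{theorem}\label{shm}
Let $E \subset \R$ be finite, with $|E| \geq B$. Suppose that there is $R$ such that, for every $j$, the $|E|^j$ sums $\sum_{i=1}^j e_iB^{-i}$ with $e_i \in E$ are distinct and $B^{-Rj}$-separated. Let $\nu$ be the law of $\sum_{i \geq 1} e_iB^{-i}$, where the $e_i$ are independent and uniform on $E$. Then $\nu(J) \ll_{E,\eps} |J|^{1-\eps}$ for all intervals $J$ and all $\eps \in (0,1)$.
\end{theorem}

We need a version which is uniform and survives nonlinear perturbation. Let $\cG_L(\eps)$ be the set of $\mathbf{c} \in [-1,1]^r$ such that
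\[ \P_{\mathbf{y} \in Y_L^r}\big(|\mathbf{c}\cdot\mathbf{y} - x| \leq 4rB^{-L}\big) \leq B^{-(1-\eps)L} \qquad \mbox{for all } x \in \R. \]
This set is open in $[-1,1]^r$. Indeed, its complement is a finite union of closed sets of the form $\{\mathbf{c} : \operatorname{diam}(\mathbf{c}\cdot Z) \leq 8rB^{-L}\}$, with $Z \subseteq Y_L^r$.

The next lemma linearises one scale at a time, as in \cite{hochman-shmerkin}.

\begin{lemma}\label{perturb}
Let $\mathbf{c}_1,\dots,\mathbf{c}_d \in \cG_L(\eps)$, and define $\pi : (\R^r)^d \to \R^d$ by $\pi(\mathbf{y}) := (\mathbf{c}_i\cdot\mathbf{y}_i)_{i \leq d}$. Let $\Theta : [0,1]^{rd} \to \R^d$ be a $C^1$ map whose derivative is everywhere within $B^{-L}$ of $\pi$ in operator norm. Let $\mathbf{y}$ have independent coordinates, each uniform on some $Y_{n'}$ with $n' \geq m$. Then $\Theta(\mathbf{y})$ lies in any given cube of side $B^{-m}$ with probability $\ll_{L,d} B^{-(1-\eps)dm}$.
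\end{lemma}
\begin{proof}
Let $\mathbf{x}$ be the centre of the cube. Let $\mathbf{y}^{(j)}$ be the truncation of $\mathbf{y}$ to $jL$ digits, and write $\mathbf{y}^{(j+1)} = \mathbf{y}^{(j)} + B^{-jL}\mathbf{w}_j$ for $0 \leq j < \lfloor m/L\rfloor$. The $\mathbf{w}_j$ are independent and uniform on $Y_L^{rd}$.

The map $\Theta$ is $(r+1)$-Lipschitz. So if $\Theta(\mathbf{y})$ is in the cube, then $|\Theta(\mathbf{y}^{(j+1)}) - \mathbf{x}| \leq (r+2)B^{-(j+1)L}$, and therefore
\[ \big|\pi(\mathbf{w}_j) - B^{jL}(\mathbf{x} - \Theta(\mathbf{y}^{(j)}))\big| \leq (r+3)B^{-L}. \]
Given $\mathbf{y}^{(j)}$, this event has probability at most $B^{-(1-\eps)dL}$. Now multiply over $j$.
\end{proof}

\begin{lemma}\label{typical}
For each $\eps \in (0,1)$ there are $L$ and $j_0$ with the following property. Let $\omega$ be a probability measure on $[-1,1]$. Suppose that for $1 \leq j \leq j_0$ it gives mass at most $5B^{-\alpha j/6}$ to every interval of length $2B^{-j}$. Then $\omega^{\otimes r}(\cG_L(\eps)) \geq \frac12$.
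\end{lemma}
\begin{proof}
Fix an integer $R$ so large that $\sum_{j \geq 1} (3B^j)^r\cdot 5B^{-\alpha Rj/6} \leq \frac12$. By a \emph{slab} we mean one of the open sets
\[ \{\mathbf{c} : |\mathbf{a}\cdot\mathbf{c}| < B^{-Rj}\}, \qquad j \geq 1, \quad \mathbf{a} \in \Z^r, \quad 0 < |\mathbf{a}| \leq B^j. \]
If $\mathbf{c}$ lies in no slab, then the numbers $\mathbf{c}\cdot\mathbf{y}$, $\mathbf{y} \in Y_j^r$, are distinct and $B^{-(R+1)j}$-separated for every $j$. So Theorem \ref{shm} applies to $E = \mathbf{c}\cdot D^r$. Truncation after $L$ digits moves the random sum by at most $rB^{-L}$, and hence $\mathbf{c} \in \cG_L(\eps/2)$ for large $L$.

Thus the slabs and the sets $\cG_L(\eps/2)$ form an open cover of $[-1,1]^r$. Take a finite subcover. By Lemma \ref{perturb} with $d = 1$ and $\Theta = \pi$, its sets of the second kind are all contained in $\cG_L(\eps)$ for a single large $L$.

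Take $j_0$ at least as large as every $Rj$ occurring among the slabs of the subcover. Fixing all coordinates but one, we see that such a slab has $\omega^{\otimes r}$-measure at most $5B^{-\alpha Rj/6}$. Together they have measure at most $\frac12$.
\end{proof}

\section{A local mean value estimate}\label{local-sec}

In this section and the next, $N := B^n$. The main result here is Proposition \ref{restriction}, which needs some definitions.

Every element of $\cS_{2n}$ is uniquely $u + bv$ with $u,v \in U_n$. A \emph{block} of level $m \leq n$ is a subset of $U_n$ obtained by fixing the $m$ leading digits. A \emph{cell} of level $\ell(I) = m$ is a set $I = P + bV$, where $P$ and $V$ are blocks of level $m$. There are $B^{\alpha m}$ such cells. Each has the form $z_I + \cS_{2(n-m)}$, where the $z_I$ are distinct multiples of $B^{n-m}$.

For a real polynomial $\Phi$ of degree at most $k$, put
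\begin{align*} g_V(u,u') & := \E_{v \in V}\, e\big(\Phi(u+bv) - \Phi(u'+bv)\big), \\ H_I(\Phi) & := \E_{u,u' \in P}|g_V(u,u')|^2. \end{align*}
Write $H = H_n$ for the function attached to the cell of level $0$. Then $H_I(\Phi) = H_{n-\ell(I)}(\Phi(z_I + \cdot))$, and Lemma \ref{box} gives
\begin{equation}\label{fourth} |\E_{x \in \cS_{2n}} e(\Phi(x))|^4 \leq H(\Phi). \end{equation}
Affine terms of $\Phi$ have no effect on $H_I$, so we work modulo them and write $\Phi = \sum_{j=2}^k\theta_jx^j$. Then $H_I$ is a function on $\T := (\R/\Z)^{k-1}$. The map $\Phi \mapsto \Phi(z_I + \cdot)$ preserves the Haar probability measure on $\T$.

Let $P',P'' \subseteq P$ be blocks of level $m \geq \ell(I)$, and let $V'$ range over the blocks of level $m$ in $V$. Then
\begin{equation}\label{gcs} \E_{u \in P', u' \in P''}\E_{V'}|g_{V'}(u,u')|^2 \leq \tfrac12\E_{V'}(H_{P'+bV'} + H_{P''+bV'}). \end{equation}
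To see this, put $\phi_{P'}(v,v') := \E_{u \in P'}e(\Phi(u+bv) - \Phi(u+bv'))$. For fixed $V'$, the left side is $\E_{v,v' \in V'}\phi_{P'}\overline{\phi_{P''}}$, while $H_{P'+bV'} = \E_{v,v' \in V'}|\phi_{P'}|^2$. Since $|g_V|^2 \leq \E_{V'}|g_{V'}|^2$, averaging \eqref{gcs} over $P',P''$ gives
\begin{equation}\label{mono} H_I \leq \E_{u,u' \in P}\E_{V'}|g_{V'}(u,u')|^2 \leq \E_{J \subseteq I,\, \ell(J) = m}H_J. \end{equation}

We write perturbations of $\Phi$ as $\Psi(x) = \sum_{j=2}^k t_j(x/N)^j$, and put $|\Psi| := |\mathbf{t}|$ and $d\Psi := d\mathbf{t}$. For a cell $I$ of level $m$, let
\[ |\Psi|_I := \max_{2 \leq j \leq k}B^{j(n-m)}|\Psi^{(j)}(z_I)|/j!. \]
The unit ball of this norm has volume $2^{k-1}B^{\kappa m}$, where $\kappa := 2 + \dots + k$. The binomial theorem gives
\begin{equation}\label{norms} |\Psi|_I \ll B^{-m}|\Psi|, \qquad |\Psi| \leq 2^{k+1}B^{km}|\Psi|_I. \end{equation}
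Define
\[ H_I^*(\Phi) := \sup_{\Psi}\frac{H_I(\Phi+\Psi)}{1 + |\Psi|_I}, \qquad A_m := \E_{\ell(I) = m}H_I^*. \]
These are positive functions on $\T$. We have $A_m \geq H$ by \eqref{mono}, and
\begin{equation}\label{slow} H_I^*(\Phi+\Psi) \leq (1 + |\Psi|_I)H_I^*(\Phi). \end{equation}

Finally, call $\Phi$ \emph{broad} if $H_I(\Phi) \leq B^{\alpha\ell(I)/4}H(\Phi)$ for all cells $I$. This implies that $H(\Phi) > 0$, since $H_I = 1$ at level $n$. Let $\tilde H = \tilde H_n$ be equal to $H$ at broad $\Phi$, and zero elsewhere.

\begin{proposition}\label{restriction}
Set $p_0 := (k-1)r$, and let $\eps > 0$. If $m$ is sufficiently large and $n \geq 2m$, then for every $\Phi$
\[ \int_{|\Psi| \leq 2^{k+1}B^m}\tilde H(\Phi+\Psi)^{p_0}\, d\Psi \ll B^{\eps m}A_m(\Phi)^{p_0}. \]
\end{proposition}
\begin{proof}
It is enough to obtain the factor $B^{\eps km}$, with $\eps < 1$. Take $L,j_0$ from Lemma \ref{typical}. Fix $m_1$ with $B^{3\alpha m_1/4} \geq 4k$. Let $m_2 \geq m_1$ be a constant to be chosen below, and put $m_3 := 4m_2 + 6$.

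Call cells $I_1,\dots,I_{k-1}$ \emph{transverse} if their levels lie in $[m_2,m_3]$ and their mutual distances are at least $B^{-m_1}N$. There are $O(1)$ such tuples. For a cell $I = P + bV$, call $(\mathbf{u},\mathbf{u}') \in P^r \times P^r$ \emph{good} if $(\mathbf{u} - \mathbf{u}')/B^{n-\ell(I)} \in \cG_L(\eps)$, and put
\[ W_I := \E_{\mathbf{u},\mathbf{u}' \in P^r}1_{(\mathbf{u},\mathbf{u}')\ \mathrm{good}}\prod_{l=1}^r|g_V(u_l,u'_l)|^2. \]

\emph{Finding transverse cells.} We first show that at any broad polynomial there are transverse cells with $H^{p_0} \ll \prod_iW_{I_i}$.

By \eqref{mono} and broadness, at least $\frac12B^{3\alpha m_1/4} \geq 2k$ cells $I$ of level $m_1$ have $H_I \geq H/2$. Taking alternate ones, we find $k-1$ of them at mutual distances at least $B^{-m_1}N$. By \eqref{mono}, the $i$th contains a cell $J_i$ of level $m_2$ with $H_{J_i} \geq H/2$.

Let $I_i$ maximise $B^{-\alpha\ell(I)/3}H_I$ over cells $I \subseteq J_i$, and let $\ell$ be its level. Then
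\[ \tfrac12B^{\alpha(\ell-m_2)/3}H \leq H_{I_i} \leq B^{\alpha\ell/4}H. \]
Since $B^{\alpha} \geq 4$, this gives $\ell \leq m_3$. So the $I_i$ are transverse, and $H_{I_i} \geq H/2$.

Write $I_i = P + bV$. Give $(u,u') \in P^2$ probability proportional to $|g_V(u,u')|^2$, and let $\omega$ be the law of $(u-u')/B^{n-\ell}$. If this quantity lies in a given interval of length $2B^{-j}$, then the block of level $\ell + j$ containing $u$ leaves at most five choices for the one containing $u'$. This allows a proportion at most $5B^{-\alpha j/2}$ of all pairs of such blocks in $P$. On each pair, the mean of $|g_V|^2$ is at most $B^{\alpha j/3}H_{I_i}$, by \eqref{gcs} and maximality. Hence $\omega$ satisfies the hypothesis of Lemma \ref{typical}, and
\[ W_{I_i} = H_{I_i}^r\,\omega^{\otimes r}(\cG_L(\eps)) \gg H^r. \]
It is therefore enough to prove the proposition with $\prod_iW_{I_i}$ in place of $\tilde H^{p_0}$, for fixed transverse cells $I_i = P_i + bV_i$, of levels $\ell_i$.\vspace*{8pt}

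\emph{Non-concentration.} Fix a good pair $(\mathbf{u}_i,\mathbf{u}'_i)$ for each $i$, and put $\mathbf{c}_i := (\mathbf{u}_i - \mathbf{u}'_i)/B^{n-\ell_i}$. Let $\Gamma(x) := (x^2,\dots,x^k)$. For $\mathbf{v} \in \prod_iV_i^r$, define
\[ \Sigma(\mathbf{v}) := \sum_{i,l}\Big(\Gamma\Big(\frac{u_{il} + bv_{il}}{N}\Big) - \Gamma\Big(\frac{u'_{il} + bv_{il}}{N}\Big)\Big). \]
We claim that every cube $\mathcal{Q}$ of side $O(B^{-m})$ satisfies
\begin{equation}\label{noncon} \P_{\mathbf{v}}(\Sigma(\mathbf{v}) \in \mathcal{Q}) \ll B^{-(1-\eps)(k-1)m}. \end{equation}

Condition on the leading $\ell'_i := 2m_3 - \ell_i \geq \ell_i$ digits of each $v_{il}$. Then $v_{il}$ is a constant plus $B^{n-\ell'_i}y_{il}$, with $y_{il}$ uniform on $Y_{n-\ell'_i}$, and $n - \ell'_i \geq m$. Regard $\Sigma$ as a function of real variables $y_{il} \in [0,1]$, and pick $\zeta_i \in I_i/N$. By the mean value theorem,
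\[ \frac{\partial\Sigma}{\partial y_{il}} = bB^{-2m_3}\big(c_{il}\Gamma''(\zeta_i) + O(B^{-m_2})\big), \]
with an implied constant depending only on $b$ and $k$.

Let $\mathsf{V}$ be the matrix with columns $\Gamma''(\zeta_i)$. Up to scaling its rows, it is a Vandermonde matrix with $B^{-m_1}$-separated nodes in $[0,1]$. So $\mathsf{V}^{-1}$ is bounded independently of $m_2$. If $m_2$ is large enough, Lemma \ref{perturb} therefore applies to $\Theta := b^{-1}B^{2m_3}\mathsf{V}^{-1}\Sigma$. The corresponding image of $\mathcal{Q}$ is covered by $O(1)$ cubes of side $B^{-m}$, and \eqref{noncon} follows.\vspace*{8pt}

\emph{Orthogonality.} Keep the good pairs fixed, and evaluate the functions $g$ at $\Phi + \Psi$. Split the range of $\mathbf{v}$ into products $Z = \prod_{i,l}V'_{il}$ of blocks of level $m$. Then
\[ \prod_{i,l}g_{V_i}(u_{il},u'_{il}) = \E_Z\,\psi_Z(\mathbf{t}), \qquad \psi_Z(\mathbf{t}) := \prod_{i,l}g_{V'_{il}}(u_{il},u'_{il}). \]
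The function $\psi_Z$ is an exponential sum in $\mathbf{t}$ with frequencies in $\Sigma(Z)$, a set of diameter $O(B^{-m})$.

Let $w_0 \geq 0$ be a Schwartz function with compactly supported Fourier transform, with $w_0 \geq 1$ on $|\mathbf{t}| \leq 2^{k+1}$. Put $w(\mathbf{t}) := w_0(B^{-m}\mathbf{t})$. Then $\int w\psi_Z\overline{\psi_{Z'}} = 0$ unless $\Sigma(Z)$ and $\Sigma(Z')$ are within $O(B^{-m})$ of each other. By \eqref{noncon},
\[ \int w\,|\E_Z\psi_Z|^2 \ll B^{-(1-\eps)(k-1)m}\int w\,\E_Z|\psi_Z|^2. \]
Sum over the good pairs, and on the right extend the sum to all pairs. By \eqref{mono}, we obtain
\[ \int w\prod_iW_{I_i} \ll B^{-(1-\eps)(k-1)m}\int w\prod_i\big(\E_{J \subseteq I_i,\, \ell(J) = m}H_J(\Phi+\Psi)\big)^r. \]
Each $I_i$ contains a proportion $\gg 1$ of the cells of level $m$. So by \eqref{norms} each inner average is $\ll (1 + B^{-m}|\mathbf{t}|)A_m(\Phi)$. The last integral is therefore $\ll B^{(k-1)m}A_m(\Phi)^{p_0}$, as required.
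\end{proof}

\section{From local to global mean values}\label{iter-sec}

Put $M_n := N^{\kappa}\int_{\T}H_n^p$ and $\tilde M_n := N^{\kappa}\int_{\T}\tilde H_n^p$, where $p = 3k^2/\alpha$ as before. The aim of this section is the following mean value theorem.

\begin{proposition}\label{mvt}
For every $\eps > 0$ we have $M_n \ll N^{\eps}$.
\end{proposition}

By Lemma \ref{peetre}, every cell $I$ of level $m$ satisfies
\begin{equation}\label{rescale} N^{\kappa}\int_{\T}(H_I^*)^p \ll B^{\kappa m}M_{n-m}. \end{equation}
We need two further inequalities. The first reduces matters to broad polynomials, and the second wins back the factor $B^{\kappa m}$.

\begin{lemma}\label{narrow}
We have $M_n \leq \sum_{m=0}^n\tilde M_{n-m}$.
\end{lemma}
\begin{proof}
Given $\Phi$, choose $I$ to maximise $B^{-\alpha\ell(I)/4}H_I(\Phi)$, and let $m$ be its level. Then $\Phi(z_I + \cdot)$ is broad with $n - m$ in place of $n$, so $H(\Phi) \leq B^{-\alpha m/4}\tilde H_{n-m}(\Phi(z_I + \cdot))$. Taking $p$th powers, summing over all cells and integrating, we get
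\[ M_n \leq \sum_mB^{(\alpha + \kappa - \alpha p/4)m}\tilde M_{n-m}. \]
Finally, $\alpha + \kappa \leq \frac12k(k+1) \leq \frac34k^2 = \alpha p/4$.
\end{proof}

\begin{lemma}\label{step}
Let $\eps > 0$. If $m$ is large and $n \geq 2km$, then
\[ N^{\kappa}\int_{\T}\tilde H^{p_0}A_{km}^{-p_0}A_m^p \ll B^{\eps m}M_{n-m}. \]
\end{lemma}
\begin{proof}
By convexity we may replace $A_m^p$ by $(H_I^*)^p$, for a single cell $I$ of level $m$. Translate the variable of integration by $\Psi$, and average over the ball $|\Psi|_I \leq 1$.

On this ball $|\Psi| \leq 2^{k+1}B^{km}$, and so $|\Psi|_J \ll 1$ for every cell $J$ of level $km$, by \eqref{norms}. By \eqref{slow}, the translation changes $H_I^*$ and $A_{km}$ only by bounded factors. By Proposition \ref{restriction}, the average of $\tilde H(\Phi+\Psi)^{p_0}$ over the ball is $\ll B^{(\eps-\kappa)m}A_{km}(\Phi)^{p_0}$. Hence
\[ \int_{\T}\tilde H^{p_0}A_{km}^{-p_0}(H_I^*)^p \ll B^{(\eps-\kappa)m}\int_{\T}(H_I^*)^p, \]
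and we conclude by \eqref{rescale}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mvt}]
Let $\lambda := \limsup(\log M_n/\log N) \leq \kappa$, and suppose that $\lambda > 0$. Put $\tau := p_0/p$. Since $r < 3/\alpha$, we have $k\tau < 1$. Choose $j \geq 1$ with $\kappa(k\tau)^j \leq \lambda/4$, and put $\eps := \lambda/(4j)$. For large $n$, set $m := \lfloor n/(2k^j)\rfloor$ and $m_i := k^im$.

The intermediate factors cancel in the product
\[ \prod_{i=0}^{j-1}\big(\tilde H^{p_0}A_{m_{i+1}}^{-p_0}A_{m_i}^p\big)^{(1-\tau)\tau^i}\cdot\big(A_{m_j}^p\big)^{\tau^j} = \tilde H^{p_0(1-\tau^j)}A_m^{p-p_0}A_{m_j}^{p_0\tau^j}, \]
and the right side is at least $\tilde H^p$. The outer exponents on the left sum to $1$. So H\"older's inequality, Lemma \ref{step} and \eqref{rescale} give
\[ \tilde M_n \ll \prod_{i=0}^{j-1}\big(B^{\eps m_i}M_{n-m_i}\big)^{(1-\tau)\tau^i}\cdot\big(B^{\kappa m_j}M_{n-m_j}\big)^{\tau^j}. \]
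For any $\lambda' > \lambda$ we have $M_{n-m_i} \ll_{\lambda'} B^{\lambda'(n-m)}$. Also $\tau^im_i \leq m$. Therefore
\[ \tilde M_n \ll_{\lambda'} B^{\lambda'(n-m) + \eps jm + \kappa(k\tau)^jm} \leq B^{\lambda'n - \lambda m/2}. \]
Taking $\lambda'$ close to $\lambda$, we get $\tilde M_n \ll N^{\lambda''}$ for some $\lambda'' \in (0,\lambda)$. By Lemma \ref{narrow} the same bound holds for $M_n$, contrary to the definition of $\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
By \eqref{window}, at the cost of a constant factor, it is enough to treat $F_{2n}$, with $N = B^n$. For each $\theta$ in the separated set, \eqref{fourth} gives a $\Phi$ with $\theta_k = \theta$ and $H(\Phi) \geq \delta^4$. Then $H^* \geq \delta^4/2$ on the box $\{\Phi + \Psi : |\Psi| < \frac12\}$. These boxes are disjoint in $\T$, and each has measure $N^{-\kappa}$. By \eqref{rescale} with $m = 0$ and Proposition \ref{mvt}, there are $\ll N^{\eps}\delta^{-4p}$ of them.
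\end{proof}

This completes the proof of Theorem \ref{hl}.

\section{Congruences}\label{cong-sec}

We turn to Theorem \ref{order}. From now on $b \geq 3$ and $D = \{d_1,d_2\}$ with $d_1 < d_2$ coprime, so that $h = d_2 - d_1$. In this section $p$ denotes a prime and $v_p$ the $p$-adic valuation.

\begin{lemma}\label{cong}
Fix $q \geq 1$, and let $\Delta_n$ be the subgroup of $\Z/q\Z$ generated by $\cS_n^k - \cS_n^k$.
\begin{enumerate}
\item If $n$ is large and $t \geq 4bk$, then $t\cS_n^k$ reduces modulo $q$ to a full coset of $\Delta_n$.
\item The set $8bk\,\cS^k$ meets every residue class modulo $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\langle c\rangle$ for the subgroup generated by $c$. We use two observations.

First, suppose that a sumset contains a coset of a subgroup $\Lambda$, and that $\Lambda'$ is obtained from $\Lambda$ by adjoining some differences $x^k - y^k$. Then at a cost of at most $[\Lambda' : \Lambda]$ further summands we obtain a coset of $\Lambda'$. Indeed, adjoin the differences one at a time, and use $i - 1$ copies of $\{x^k,y^k\}$ when the order of the group is multiplied by $i$.

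Second, if $p \nmid x$ and $p \mid c$, with $4 \mid c$ when $p = 2$, then
\begin{equation}\label{lte} v_p((x+c)^k - x^k) = v_p(kc). \end{equation}
For $p \mid b$ we apply this with $x$ ending in a digit $d$ prime to $p$, and with $c$ a multiple of $b'$. Here $b' := b^2$ if $p = 2$ and $4 \nmid b$, and $b' := b$ otherwise. Note that $v_p(b') \leq v_p(2b)$.

(1) By Lemma \ref{equi}, we may treat $q_1$ and the prime powers in $q_2$ separately. If $p \mid q_2$, the variables range over a coset $c + h\Z_p$. This is either $h\Z_p$ or of the form $c(1 + p^e\Z_p)$ with $e \geq 1$. In the first case $4k$ summands give all of $h^k\Z_p$, since every $p$-adic integer is a sum of $4k$ $k$th powers \cite[Lemmas 2.13 and 2.15]{vaughan}. In the second case the $k$th powers already form an additive coset.

Modulo $q_1$, take $b-1$ variables ending in $d_1$ and $b-1$ ending in $d_2$, with all other digits initially $d_1$. Let $i \geq 2$. Changing the $b^i$-digit of a variable ending in $d$ increases its $k$th power by $khb^id^{k-1}$ modulo $khb^{i+1}\Z_p$, for each $p \mid b$. This follows from $\binom kj = \frac kj\binom{k-1}{j-1}$ and $v_p(j) \leq j-1$. As $d_1^{k-1}$ and $d_2^{k-1}$ are coprime, we can choose the digits for $i = 2,3,\dots$ in turn to reach any element of a certain coset of $\langle khb^2\rangle$.

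Now adjoin the differences with $x,y \in \cS_n$ and $x \equiv y \pmod b$. They lie in $\langle hb\rangle$, so the cost is at most $kb$. By \eqref{lte} with $c = hb'$, the new group contains $\langle 2khb\rangle$. The remaining differences from $\cS_n$ lie in $\langle h\rangle$, so they cost at most $2kb$. The total is at most $2b + 3bk \leq 4bk$.

(2) Apply (1) with $R_n \equiv 1 \pmod{q_2}$. Then $\Delta_n \supseteq \langle 2khb\rangle$. We have just seen this at primes dividing $b$. At other primes the variables range over $d_1 + h\Z_p$. This contains $0$ and $1$ if $p \nmid h$, and otherwise \eqref{lte} applies with $x = d_1$, $c = 2h$.

Starting from a coset of $\langle 2khb\rangle$, adjoin the differences with $x,y \in \cS$ and $x \equiv y \pmod b$. They lie in $\langle b\rangle$, so the cost is at most $2kh$. The new group contains $\langle 2kb\rangle$. For $p \mid b$, this follows from \eqref{lte} with $c = db'$, which corresponds to prefixing the digit $d$. For $p \nmid b$, take $x = d$ prime to $p$ and $y = dR_j$ with $j \geq 1$ and $p \mid R_j$.

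Finally, adjoin $d_1^k - 0^k$ and $d_2^k - 0^k$, at a cost of at most $2kb$.
\end{proof}

\section{The order of the basis}\label{order-sec}

In this section we prove Theorem \ref{order}. We again write $N = b^n$, and set
\[ \sigma := \rho^k, \qquad T := 200bk^2, \qquad s_0 := \lfloor 24k^2\log_2b\rfloor + 1 \leq 25bk^2. \]
Let $\mathfrak{J}$ and $M$ be given by Theorem \ref{hl} and \eqref{good-class}, with $s = s_0$.\vspace*{8pt}

\emph{Gaps.} Let $K^* := \{0\} \cup \bigcup_{j \in \Z}b^jK$, and $A := (K^*)^k$. A \emph{gap} of either set is a component of its complement in $[0,\infty)$. The \emph{principal} gaps of $K^*$ are the dilates by powers of $b$ of
\begin{equation}\label{principal} (x,y) = (0.d_2d_2\dots,\ d_1.d_1d_1\dots) \quad \mbox{or} \quad (0.d_1d_2d_2\dots,\ 0.d_2d_1d_1\dots), \end{equation}
the first being present only if $d_1 \geq 1$. We use the same term for their images in $A$. The two ratios $y/x$ are those in the definition of $\rho$. When $d_1 \geq 1$ their product is at least $b/2$, and when $d_1 = 0$ we have $\rho = b-1$. So $\rho^2 \geq b/2$.

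Any other gap is a dilate of $(c+x,c+y)$, with $(x,y)$ of the second kind and $c \geq 1 \geq x$. Its ratio is at most $\frac12(1+\rho) \leq 0.91\rho$. Thus every gap $(a,a')$ of $A$ has $a'/a \leq \sigma$, and is principal if $a'/a > 0.9\sigma$.

For $(x,y)$ as in \eqref{principal}, the integers
\[ \tilde x := xN - \frac{d_2}{b-1} \in \cS_n, \qquad \tilde y := yN - \frac{d_1}{b-1} \]
are consecutive elements of $\cS$. Since $d_1/y < d_2/x$, we have
\begin{equation}\label{excess} \tilde y^k - (y/x)^k\tilde x^k \gg N^{k-1} \qquad \mbox{for large } n. \end{equation}

\begin{lemma}\label{gstar}
We have $\sigma < G^* \leq \lfloor\sigma\rfloor + 1 + 8bk$. If $D = \{0,1\}$ and $\sigma \geq 4bk$, then $G^* = \sigma + 1$.
\end{lemma}
\begin{proof}
Fix $q$, and take a gap \eqref{principal} with $y/x = \rho$. If $n$ is large and $\tilde y^k - q \leq m < \tilde y^k$, then by \eqref{excess} any solution of \eqref{local} has more than $\sigma$ nonzero terms. This gives the lower bound.

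For the upper bound, put $t := \lfloor\sigma\rfloor + 1$, and choose a small $\eta > 0$ with $t(1-3\eta)^k \geq \sigma$. For large $m$, the set $K^*$ meets $(1-2\eta)m^{1/k}[\rho^{-1},1]$, say at $b^n\zeta$ with $\zeta \in K$ and $\zeta \geq 1/b$. Any $t$ elements of $\cS_n$ sharing enough leading digits with $\zeta$ satisfy the inequalities in \eqref{local}; the number of digits needed does not depend on $m$. By Lemma \ref{cong} (2), a further $8bk$ bounded summands correct the residue.

If $D = \{0,1\}$, then $\Delta_n = \Z/q\Z$. When $t \geq 4bk$, Lemmas \ref{cong} (1) and \ref{equi} show that the first $t$ summands can already be given the right residue.
\end{proof}

The first paragraph of this proof also justifies the example in the introduction. If $D = \{1,b-1\}$ and $k = 2b^j$, every nonzero element of $\cS^k$ is $1$ modulo $q := bk/2$. Taking $m \equiv \lfloor\sigma\rfloor \pmod q$ forces at least $\lfloor\sigma\rfloor + q$ nonzero terms.\vspace*{8pt}

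\emph{Filling intervals.} Below we consider sequences of pairs $(m,n)$ with $n \to \infty$. The next lemma is the only place where Theorem \ref{hl} is used. Its first half is a thickness argument of the kind going back to Hall \cite{hall}.

\begin{lemma}\label{fill}
Let $x \in K \setminus \{0\}$ and $a := x^k$. The following holds for at least one of the intervals $\Lambda = (-2,0)$ and $\Lambda = (0,2)$, and for the first if $A$ misses $(a,2a]$. Let $t \geq T-1$ be an integer, and suppose that $m/N^k \to \xi \in (t + \Lambda)a$. If $m$ is congruent modulo $M$ to an element of $t\cS_n^k$, then eventually $m \in t\cS_n^k$.
\end{lemma}
\begin{proof}
A \emph{piece} of $K$ is a subset obtained by fixing some number, possibly zero, of leading digits. Let $K'$ be the largest piece containing $x$ with diameter at most $x/(4k)$. Its diameter is at least $x/(4bk)$. Let $[x_-,x_+]$ be its convex hull. Then $(x_+/x_-)^k \leq \frac43$. So $x_+^k - x_-^k \geq a/(8b)$, and on the hull the derivative of $\zeta^k$ lies in an interval $[\lambda,2\lambda]$.

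Put $t' := t - s_0 - 4bk \geq 100b$. We claim that $t'(K')^k = [t'x_-^k,t'x_+^k]$. Take $t'$ pieces inside $K'$ of a common diameter $w$, and consider the sum of the $k$th powers of their hulls. Replace each piece by its left subpiece, and then switch to right subpieces one at a time. Each resulting interval has length at least $t'\lambda w/b$, and each switch moves the left endpoint by at most $2\lambda w$. These intervals therefore cover the original one. Iterating proves the claim.

It follows that $t'(K')^k \supseteq (t' + \Lambda)a$, for a choice of $\Lambda$ depending only on $x$. If $A$ misses $(a,2a]$, then $x_+ = x$ and we may take $\Lambda = (-2,0)$.

The point $s_0a$ is in the support of $\mathfrak{J}$. So there is a nearby $\xi_0$ with $\mathfrak{J}(\xi_0) > 0$ and
\[ \xi - \xi_0 - 4bka = \zeta_1^k + \dots + \zeta_{t'}^k, \qquad \zeta_i \in K. \]
Subtract from $m$ the $k$th powers of elements $z_i \in \cS_n$ with $z_i/N \to \zeta_i$. By Lemma \ref{cong} (1), we can subtract $4bk$ more elements of $\cS_n^k$ so that the remainder lies in the class given by \eqref{good-class}. By Lemma \ref{equi}, these may all be taken of size $(a + o(1))N^k$. The remainder is then $(\xi_0 + o(1))N^k$, and by Theorem \ref{hl} it eventually lies in $s_0\cS_n^k$.
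\end{proof}

For $\xi > 0$, let $\gamma(\xi)$ be the least $s$ such that, whenever $m/N^k \to \xi$, we eventually have $m \in s\cS^k$. Then $\gamma(b^k\xi) = \gamma(\xi)$, and $G \leq \sup\gamma$ by compactness. Also $\gamma(\xi + a) \leq \gamma(\xi) + 1$ for $a \in A$. Lemma \ref{fill}, with $8bk$ bounded summands to correct the residue, gives
\begin{equation}\label{basic} \gamma(ua) \leq u + 1 + 8bk \leq u + T \qquad (a \in A \setminus \{0\},\ u \geq T). \end{equation}

Given $\xi$, let $a \leq \xi/T \leq a'$ be the nearest points of $A$ to $\xi/T$ on either side. We call them the \emph{neighbours} of $\xi/T$; they coincide if $\xi/T \in A$. There is an integer $j$ with
\begin{equation}\label{decomp} \xi = ja' + ua, \qquad 0 \leq j \leq T, \quad T \leq u \leq T + a'/a. \end{equation}
By \eqref{basic},
\begin{equation}\label{crude} \gamma(\xi) \leq a'/a + 3T \leq \sigma + 3T. \end{equation}

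\emph{The exact value.} The critical targets lie just below the top of a principal gap.

\begin{lemma}\label{critical}
Suppose that $\sigma \geq 1000T$. Let $(a,a')$ be a principal gap of $A$, and let $0 \leq J \leq 2T$ be an integer. If $0.8\sigma a \leq \xi \leq a' - Ja$, then $\gamma(\xi) \leq G^* - J$.
\end{lemma}
\begin{proof}
Put $s := G^* \leq 2\sigma$. We may assume that $(a,a') = (x^k,y^k)$ with $(x,y)$ as in \eqref{principal}. Let $m/N^k \to \xi$. It suffices to represent $m$ along a subsequence, so we pass to subsequences freely.

Apply \eqref{local}, with $q = M$, to the integer in $[\tilde y^k - M,\tilde y^k)$ which is congruent to $m + J\tilde x^k$. We obtain $z_1,\dots,z_s \in \cS$ with
\begin{equation}\label{zi} \sum_iz_i^k \equiv m + J\tilde x^k \pmod M, \qquad z_i/N \to \zeta_i \in K^* \cap [0,x], \end{equation}
and $\sum_iz_i^k \geq \tilde y^k - M$. In particular $\sum_i\zeta_i^k \geq a'$.

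We claim that this last inequality can be made strict while keeping \eqref{zi}. Suppose that equality holds. If some $\zeta_i > 0$ is not the left endpoint of a gap, Lemma \ref{equi} lets us increase it slightly without changing $z_i$ modulo $M$. If some $\zeta_i = 0$ and $z_i$ is unbounded, choose $l \geq 1$ such that the part of $M$ prime to $b$ divides $R_l$. Prefixing $l$ digits $d_2$ to a long $z_i$ does not change it modulo $M$, and by doing so repeatedly we can arrange that $0 < \zeta_i \leq x$.

Otherwise, for each $i$, either $z_i$ is bounded or $\zeta_i$ is the left endpoint of a gap. In the latter case $(z_i + \frac{d_2}{b-1})/N$ lies in $K^*$ and tends to $\zeta_i$, so it is eventually at most $\zeta_i$. This implies $z_i \leq (\zeta_i/x)\tilde x$. Hence $\sum_iz_i^k \leq (y/x)^k\tilde x^k + O(1)$, contradicting \eqref{excess}. The claim is proved.

At least $a'/a - s/4 \geq 3T$ of the $\zeta_i$ exceed $x/2$. All points of $K^* \cap (x/2,x]$ lie in $K$, so the corresponding $z_i$ are eventually in $\cS_n$. Relabel so that $z_1,\dots,z_{T+J}$ are among them, and put
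\[ m' := m - \sum_{i>T+J}z_i^k, \qquad \xi' := \xi - \sum_{i>T+J}\zeta_i^k. \]
By \eqref{zi} and Lemma \ref{cong} (1), $m'$ is congruent modulo $M$ to an element of $T\cS_n^k$. By the claim, $\xi' < \xi - a' + (T+J)a \leq Ta$.

Now replace the $z_i$ with $i > T+J$, one at a time, by the least element of $\cS$ in the same class modulo $M$. This raises $\xi'$ towards $\xi > Ta$ in steps of at most $a$. Stop when $(T-1)a \leq \xi' < Ta$. Lemma \ref{fill} then gives $m' \in T\cS_n^k$, and so $m \in (s-J)\cS^k$.
\end{proof}

For a general target we will have to spend some summands at the tops of gaps. The next lemma shows that each of them can pay for itself.

\begin{lemma}\label{raise}
Suppose that $\sigma \geq 1000T$. Let $a''$ be the right endpoint of a gap of $A$ with ratio greater than $0.9\sigma$, and let $0 < a \leq a''/(0.9\sigma)$. Then $A$ meets $[a'' + 3a, a'' + 6ba]$.
\end{lemma}
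\begin{proof}
We may assume that $a'' = y^k$, with $(x,y)$ as in \eqref{principal}. Changing one digit of $y$ shows that $y + w_0b^{-l} \in K^*$ for all $l \geq 0$. Here $w_0 = h \geq y/b$ for the first kind of gap, and $w_0 = h/b^2 \geq (y-x)/b$ for the second. Since $(y/x)^2 \geq 0.9\rho^2 \geq 1.35$, we have $w_0 \geq y/(8b)$ in both cases. Thus $kw_0y^{k-1} \geq 3a$.

Take the least $w = w_0b^{-l}$ with $kwy^{k-1} \geq 3a$. Then $kwy^{k-1} < 3ba \leq y^k$, and so $3a \leq (y+w)^k - y^k \leq 2kwy^{k-1} \leq 6ba$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
We first show that $G \leq G^*$ when $\sigma \geq 1000T$. Let $\xi_0 := \xi > 0$. Given $\xi_i$, let $a_i \leq a'_i$ be the neighbours of $\xi_i/T$. Stop if $a'_i/a_i \leq 0.9\sigma$, or $\xi_i \leq a'_i$, or $i = T$. Otherwise put $\xi_{i+1} := \xi_i - a'_i > 0$ and continue. Let $l \leq T$ be the index at which we stop, and write $a := a_l$, $a' := a'_l$.

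If $a'/a \leq 0.9\sigma$, then \eqref{crude} gives $\gamma(\xi) \leq 0.9\sigma + 4T < G^*$. So suppose that $a'/a > 0.9\sigma$. We can write
\[ \xi = \sum_{i<l}a'_i + ja' + ua, \qquad 0 \leq j \leq l, \quad T \leq u \leq a'/a + l. \]
Indeed, take $j = 0$ if $\xi_l \leq a'$, and otherwise use \eqref{decomp}, since then $l = T$. If $u \leq 0.9\sigma$, then \eqref{basic} gives $\gamma(\xi) \leq 0.9\sigma + 3T < G^*$.

Suppose finally that $u > 0.9\sigma$. For $i < l$ we have $a'_i \geq a'$, so Lemma \ref{raise} applies with $a'' = a'_i$. Increase these terms one at a time, within $A$, until their total has grown by at least $3la$. It has then grown by at most $(3l + 6b)a$. To compensate, $u$ is replaced by some $u'$ with $0.8\sigma \leq u' \leq a'/a - 2l$. By Lemma \ref{critical},
\[ \gamma(\xi) \leq l + j + \gamma(u'a) \leq l + j + G^* - 2l \leq G^*. \]
Thus $G = G^*$ whenever $\sigma \geq 1000T$.

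Now $\sigma \geq (b/2)^{k/2} \geq \frac b2(\frac32)^{k/2-1}$. So there is an absolute constant $k_0$ such that $\sigma \geq 1000T$ whenever $k \geq k_0$. For $k < k_0$ we have $T \leq 200k_0^2b$. Hence $\sigma \geq Cb$ implies $\sigma \geq 1000T$, for a suitable absolute $C$. This proves (2), and (3) follows from Lemma \ref{gstar}.

The lower bound in (1) is contained in Lemma \ref{gstar}, as is the upper bound for $k \geq k_0$. For $k < k_0$, the upper bound follows from \eqref{crude}.
\end{proof}

\appendix

\section{Two standard inequalities}

The first inequality is obtained by repeated use of Cauchy-Schwarz. A proof is given in \cite[Proposition A.2]{green}.

\begin{lemma}\label{box}
Let $X_1,\dots,X_d$ be nonempty finite sets, and let $\phi$ be a real function on their product $X$. For each $i$, let $\psi_i$ be a complex function on $X$, bounded by $1$ and independent of the $i$th coordinate. Then
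\[ \Big|\E_{x \in X}\,e(\phi(x))\prod_i\psi_i(x)\Big|^{2^d} \leq \E_{x^0,x^1 \in X}\,e\Big(\sum_{\omega \in \{0,1\}^d}(-1)^{\omega_1 + \dots + \omega_d}\phi(x_1^{\omega_1},\dots,x_d^{\omega_d})\Big). \]
\end{lemma}

The second is a form of Peetre's maximal inequality \cite{peetre}. We use the notation of Section \ref{local-sec}.

\begin{lemma}\label{peetre}
For $p > k - 1$ and every cell $I$, we have $\int_{\T}(H_I^*)^p \ll_p \int_{\T}H_I^p$.
\end{lemma}
\begin{proof}
After translating by $z_I$ and changing $n$, we may assume that $I$ has level $0$. Let $H^{\circ}(\Phi) := \sup_{|\Psi| \leq 1}H(\Phi+\Psi)$. The function $H$ is a trigonometric polynomial of degree at most $2N^j$ in $\theta_j$. By Bernstein's inequality, each application of $N^{-j}\partial/\partial\theta_j$ multiplies the $L^p$ norm of such a polynomial by at most $4\pi$. Taylor expansion therefore gives $\Vert H^{\circ}\Vert_p \leq e^{4\pi(k-1)}\Vert H\Vert_p$. Finally,
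\[ H^*(\Phi)^p \ll_p \sum_{\Psi}(1 + |\Psi|)^{-p}H^{\circ}(\Phi+\Psi)^p, \]
where the sum is over those $\Psi$ with $\mathbf{t} \in \Z^{k-1}$. Integrating over $\Phi$ gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{biggs-1} K. D. Biggs, \emph{Efficient congruencing in ellipsephic sets: the quadratic case}, Acta Arith. \textbf{200} (2021), 331--348.

\bibitem{biggs-2} K. D. Biggs, \emph{Efficient congruencing in ellipsephic sets: the general case}, Int. J. Number Theory \textbf{19} (2023), 169--197.

\bibitem{biggs-brandes} K. D. Biggs and J. Brandes, \emph{A minimalist version of the circle method and Diophantine problems over thin sets}, arXiv:2304.07891.

\bibitem{bdg} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. \textbf{184} (2016), 633--682.

\bibitem{bourgain-guth} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

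\bibitem{chow-dietmann} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.

\bibitem{ctv} K. P. Costello, T. Tao and V. Vu, \emph{Random symmetric matrices are almost surely nonsingular}, Duke Math. J. \textbf{135} (2006), 395--413.

\bibitem{cui-ma} L. Cui and M. Ma, \emph{On arithmetic properties of Cantor sets}, arXiv:2111.05489.

\bibitem{green} B. Green, \emph{Waring's problem with restricted digits}, Compos. Math. \textbf{161} (2025); arXiv:2309.09383.

\bibitem{hall} M. Hall, Jr., \emph{On the sum and product of continued fractions}, Ann. of Math. \textbf{48} (1947), 966--993.

\bibitem{hochman} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem{hochman-shmerkin} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. \textbf{175} (2012), 1001--1059.

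\bibitem{peetre} J. Peetre, \emph{On spaces of Triebel-Lizorkin type}, Ark. Mat. \textbf{13} (1975), 123--130.

\bibitem{shmerkin} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. \textbf{189} (2019), 319--391.

\bibitem{vaughan} R. C. Vaughan, \emph{The Hardy-Littlewood method}, 2nd ed., Cambridge University Press, 1997.

\bibitem{wooley} T. D. Wooley, \emph{Vinogradov's mean value theorem via efficient congruencing}, Ann. of Math. \textbf{175} (2012), 1575--1627.

\end{thebibliography}

\end{document}
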